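\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assum}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Imm}{\operatorname{Im}}

\begin{document}

\title{On the failure of the Poisson law for the eigenvalue spacings of large random symmetric Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $n\times n$ real symmetric Toeplitz matrix built from independent and identically distributed variables. Hammond and Miller conjectured in 2005 that its local eigenvalue spacings become Poissonian as $n\to\infty$. We disprove this conjecture. For Gaussian entries, we show that small clusters of eigenvalues are more frequent than in a Poisson process, by at least a logarithmic factor. Consequently there is no energy, the centre of the spectrum included, at which the rescaled eigenvalues converge to a Poisson process. For every entry distribution with finite moments, we also show that the law of a single spacing can be exponential only on a set of energies of finite Lebesgue measure. The main tool is the expression of an inverse Toeplitz matrix through orthogonal polynomials, which we use for a symbol that changes sign.
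\end{abstract}

\section{Introduction}

\subsection{Problem addressed and motivation}

Let $t_0,t_1,\ldots$ be independent and identically distributed real random variables with zero mean and unit variance. We denote by $\lambda_1\le\cdots\le\lambda_n$ the eigenvalues of
\[
T=\frac{1}{\sqrt n}\,\big(t_{|k-l|}\big)_{k,l=1,\ldots,n}.
\]
Their empirical distribution converges to a deterministic measure $\mu$ \cite{BDJ,HM}, which has a bounded density \cite{SV}. Neighbouring eigenvalues are therefore compared on the scale $1/n$, and we put
\[
g_k=n(\lambda_{k+1}-\lambda_k).
\]
Hammond and Miller \cite{HM} computed the central spacings of Gaussian matrices of this kind and obtained a histogram close to the exponential density. They conjectured that the local spacings are Poissonian in the limit. In its usual sense, this means that the rescaled eigenvalues behave as a Poisson process, so that consecutive spacings are independent and exponential. A weaker reading only asks that each single spacing be exponential. We show that the conjecture is false under both readings. For Gaussian entries, the first one fails at every energy.

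Our starting point is the work of Loubaton and Mestre \cite{LM} on block correlation matrices of time series. They write a Toeplitz covariance matrix $\mathcal R$ as an integral of rank-one Fourier matrices against its symbol. The key step of their analysis is then to express the quadratic form of $\mathcal R^{-1}$ at a Fourier vector through the orthogonal polynomials of the symbol. Their symbol is positive, and they obtain a global limit law. We apply the same idea to $T-\lambda$, whose symbol is random and changes sign, and we use it at two different frequencies. It tells us how to modify the symbol at these two frequencies so that $\lambda$ becomes a double eigenvalue. Counting these modifications shows that close eigenvalues are too frequent for a Poisson law.

\subsection{On the literature}

The rigorous theory of $T$ has mostly dealt with global quantities and with the edge of the spectrum. Besides \cite{BDJ,HM,SV}, we mention the asymptotics of the largest eigenvalue \cite{SV2}, and the recent works \cite{BV} on convergence in $*$-moments and \cite{KMS} on linear statistics. We know of no earlier theorem that decides whether the bulk statistics are Poissonian.

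The closest work is numerical. Bogomolny \cite{B} found that the spectra of the symmetric and of the skew-symmetric eigenvectors of $T$ are each close to the semi-Poisson law, and that their union is close to the Poisson law. He related this to the slow off-diagonal decay of $T$ in the Fourier basis; see also \cite{BG}. The excess that we establish for Gaussian entries is only logarithmic, so it does not conflict with these simulations.

Several of our ingredients are known. Independent Gaussian Fourier coordinates were combined with spectral averaging in \cite{SV}. The rank of the commutator of a Toeplitz matrix with the shift is at most two \cite{KKM}, and the kernel of a Toeplitz matrix is spanned by shifts of one vector \cite{HR}. Lemma \ref{le:cluster} is an approximate version of the latter fact. The proof of Lemma \ref{le:minami} is that of \cite{CGK}, and Lemma \ref{le:signs} uses fractional moments of resolvents in the spirit of \cite{AM}. Finally, the principle that all scales contribute equally to a count of resonances goes back to Levitov \cite{L}.

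\subsection{Assumptions}

\begin{assum}\label{as:general}
The variables $t_k$ are independent and identically distributed, with zero mean, unit variance and finite moments of all orders.
\end{assum}

This is the setting of \cite{HM}. The variable $t_0$ only translates the spectrum and has no effect on the $g_k$. We will use the following published facts. Under Assumption \ref{as:general}, $n^{-1}\E\Tr T^p$ converges for each $p$ to the $p$th moment of $\mu$. The measure $\mu$ does not depend on the law of the entries and is determined by its moments \cite{BDJ,HM}. Its distribution function $F_\mu$ is Lipschitz \cite{SV}.

\begin{assum}\label{as:gauss}
The variables $t_k$ are independent and $\mathcal N(0,1)$ distributed.
\end{assum}

\subsection{Main results}

Let $r_k\le r_k'$ be the two smallest of the numbers $n|\lambda_l-\lambda_k|$, $l\ne k$. For an interval $I$ and $s>0$, we define
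\[
N_2(I,s)=\#\{k:\lambda_k\in I,\ r_k\le s\},\qquad
N_3(I,s)=\#\{k:\lambda_k\in I,\ r_k\le s,\ r_k'\le\sqrt s\}.
\]
For a Poisson process with intensity of order $n$, the expectations of these counts would be $O(n|I|s)$ and $O(n|I|s^{3/2})$. The left hand side of \eqref{eq:main} below would then be $O(n|I|s)$.

\begin{theorem}\label{th:gauss}
Let Assumption \ref{as:gauss} hold.

(i) For each $E_0>0$ there is a constant $c>0$ with the following property. If $0<s\le10^{-4}$ and $n\ge n_0(s,E_0)$, then every interval $I\subset[-E_0,E_0]$ of length $|I|\ge1/n$ satisfies
\begin{equation}\label{eq:main}
\E N_2(I,s)+s^{-1/4}\,\E N_3(I,s)\ \ge\ c\,n|I|\;s\log\frac1s .
\end{equation}

(ii) Let $E\in\R$. No subsequence of the point processes $\Xi_n=\sum_k\delta_{n(\lambda_k-E)}$ converges in law to a process with locally bounded two-point and three-point correlation functions. In particular, none converges to a homogeneous Poisson process.

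(iii) Let $I$ be a bounded interval with $|I|>0$, and let $\tilde g_k=n(F_\mu(\lambda_{k+1})-F_\mu(\lambda_k))$ be the unfolded spacings. No subsequence of the measures
\[
\frac{1}{n\mu(I)}\,\E\sum_{1<k<n,\ \lambda_k\in I}\delta_{(\tilde g_{k-1},\tilde g_k)}
\]
converges weakly to the law of two independent standard exponential variables.
\end{theorem}

Since $N_2$ and $N_3$ do not exceed the number of eigenvalues in $I$, item (i) implies that $\mu(I)>0$ whenever $|I|>0$. We may thus divide by $\mu(I)$, here and below.

Our second result concerns a single spacing and general entries. For a bounded open interval $I$, the mean value of the $g_k$ in $I$ is asymptotically $|I|/\mu(I)$. The expected proportion of the eigenvalues in $I$ that have a neighbour within $\varepsilon$ mean spacings is
\[
f_n(I,\varepsilon)=\frac{1}{n\mu(I)}\,\E N_2\Big(I,\frac{\varepsilon|I|}{\mu(I)}\Big).
\]

\begin{defn}
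The spacing is \emph{exponential at} $E$ if, for each $\varepsilon>0$ and with $I=(E-\eta,E+\eta)$,
\[
\lim_{\eta\to0}\ \limsup_{n\to\infty}\ \frac{1}{n\mu(I)}\,\E\,\#\Big\{k<n:\lambda_k\in I,\ g_k\le\frac{\varepsilon|I|}{\mu(I)}\Big\}=1-e^{-\varepsilon}.
\]
\end{defn}

\begin{theorem}\label{th:general}
Let Assumption \ref{as:general} hold.

(i) For each $\varepsilon>0$, the union of all bounded open intervals $I$ such that $\limsup_nf_n(I,\varepsilon)\le1/4$ has Lebesgue measure at most $144/\varepsilon$.

(ii) The energies at which the spacing is exponential lie in a set of Lebesgue measure at most $1440$.
\end{theorem}

\begin{remark}
We do not identify the local limit, and we do not prove that it exists. We expect that the first term alone satisfies \eqref{eq:main}, but we have not proved this. At a prescribed energy such as $E=0$, our results therefore exclude the Poisson process without determining the law of a single spacing. That law is addressed by Theorem \ref{th:general}, which does not locate the exceptional energies.
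\end{remark}

\subsection{Outline of the proofs}

\begin{enumerate}
\item[(i)] In Section \ref{sec:prelim}, the matrix $T$ is split into an even and an odd part. Both are linear in the values $d_1,\ldots,d_n$ of the symbol at frequencies $\theta_1,\ldots,\theta_n$.
\item[(ii)] Section \ref{sec:pair} considers an even and an odd eigenvalue that are close to each other and far from all the others. Their Jacobian with respect to $(d_i,d_j)$ essentially contains a factor $|\theta_i-\theta_j|$.
\item[(iii)] Section \ref{sec:double} shows that a bounded change of $(d_i,d_j)$ makes a given $\lambda$ an eigenvalue of both parts. The average probability that this succeeds is bounded below, uniformly in the scale of $|\theta_i-\theta_j|$.
\item[(iv)] Section \ref{sec:count} combines the last two facts by a change of variables. Each scale of $|\theta_i-\theta_j|$ between $s^{1/4}$ and $1$ contributes a term of order $n|I|s$, which proves Theorem \ref{th:gauss}.
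\item[(v)] Section \ref{sec:general} deduces Theorem \ref{th:general} from a deterministic bound on the isolated eigenvalues.
\end{enumerate}

\subsection{Notations}

We write $|\cdot|$ for the Lebesgue measure of a set, $\|\cdot\|$ for the Euclidean and spectral norms, and $(e_k)$ for the canonical basis. The matrix $R$ reverses the order of the coordinates. A vector $x$ is \emph{even} if $Rx=x$ and \emph{odd} if $Rx=-x$. The shift $U$ is defined by $Ue_k=e_{k+1}$ for $k<n$ and $Ue_n=0$, so that $RUR=U^\top$. For $x\in\R^p$ we set
\[
\hat x(\theta)=\sum_{k=1}^px_k\,e^{\ii(k-(p+1)/2)\theta}.
\]
This function is real if $x$ is even, and purely imaginary if $x$ is odd. The letters $c,C$ denote positive constants that depend at most on $E_0$ and may change from line to line.

\subsection{Background on three classical inequalities}

First, if $\Phi:\R^2\to\R^2$ is Lipschitz and $\mathcal B$ is compact, the area formula \cite[Ch.~3]{EG} gives
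\begin{equation}\label{eq:area}
|\Phi(\mathcal B)|\le\int_{\mathcal B}|\det D\Phi|.
\end{equation}
Second, let $f$ be a rational function mapping the upper half-plane into itself. Then $\operatorname{Re}\sqrt{-\ii f}$ is a positive harmonic function that dominates $|f|^{1/2}/\sqrt2$. This yields Kolmogorov's inequality
\begin{equation}\label{eq:kolmogorov}
\frac1\pi\int_\R\frac{|f(\tau)|^{1/2}}{1+\tau^2}\,d\tau\le\sqrt2\,|f(\ii)|^{1/2}.
\end{equation}
Third, let $d\sim\mathcal N(0,2I_n)$, $h\in\R^n$, and let $\mathcal G$ be a Borel set. The Cauchy--Schwarz inequality, applied to the likelihood ratio, gives
\begin{equation}\label{eq:shift}
\operatorname{Prob}(d+h\in\mathcal G)\le e^{\|h\|^2/4}\operatorname{Prob}(d\in\mathcal G)^{1/2}.
\end{equation}

\section{Preliminary results on the matrix $T$}\label{sec:prelim}

\subsection{Representation in the frequency domain}

Let $\theta_j=\pi(j-\frac12)/n$ for $j=1,\ldots,n$, and let $\mathcal M=\{j:\pi/4\le\theta_j\le3\pi/4\}$. We have $\sum_j\cos p\theta_j=0$ for every integer $p$ with $0<|p|<2n$. Hence
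\[
t_k=\frac1{\sqrt n}\sum_{j=1}^nd_j\cos k\theta_j,\qquad k=0,\ldots,n-1,
\]
defines a linear bijection between $d\in\R^n$ and $(t_0,\ldots,t_{n-1})$, and for $x\in\R^n$,
\begin{equation}\label{eq:symbol}
\|x\|^2=\frac1n\sum_j|\hat x(\theta_j)|^2,\qquad
x^\top Tx=\frac1n\sum_jd_j|\hat x(\theta_j)|^2.
\end{equation}
The matrix $T$ commutes with $R$. Let $T^+$ and $T^-$ be its restrictions to the even and to the odd vectors. For an even $x$ and an odd $y$ we write
\[
X_j=n^{-1/2}\hat x(\theta_j),\qquad Y_j=-\ii\,n^{-1/2}\hat y(\theta_j).
\]
By \eqref{eq:symbol}, $T^\pm=\sum_jd_jw_j^\pm(w_j^\pm)^\top$, where $w_j^\pm$ represent the real linear forms $x\mapsto X_j$ and $y\mapsto Y_j$. The matrices $w_j^\pm(w_j^\pm)^\top$ add up to the identity of the corresponding subspace.

The spectrum of $T$ is simple for almost every $d$. Indeed, the discriminant of its characteristic polynomial is a polynomial in $d$, and it does not vanish when $t_1$ is the only non-zero entry. Eigenvectors will always have unit norm and be even or odd. Where the spectrum is simple, the derivative with respect to $d_j$ of the eigenvalue of $x$ is $X_j^2$, and that of the eigenvalue of $y$ is $Y_j^2$. The Jacobian of these two eigenvalues with respect to $(d_i,d_j)$ is thus
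\[
\mathcal J_{ij}=X_i^2Y_j^2-X_j^2Y_i^2,\qquad\text{and}\qquad\sum_{i,j}|\mathcal J_{ij}|\le2.
\]

We denote by $\PP'$ the law under which the $d_j$ are independent and $\mathcal N(0,2)$. Under $\PP'$ the $t_k$ are independent and Gaussian, with variance $1$ for $k\ge1$ and variance $2$ for $k=0$. The law $\PP$ of Assumption \ref{as:gauss} therefore satisfies
\begin{equation}\label{eq:density}
d\PP=\sqrt2\,e^{-t_0^2/4}\,d\PP'.
\end{equation}

\begin{lemma}\label{le:minami}
Under Assumption \ref{as:gauss}, the number $N(I)$ of eigenvalues in an interval $I$ satisfies $\E N(I)^2\le C(n|I|+n^2|I|^2)$. Moreover, if $x^{(k)}$ is the eigenvector associated with $\lambda_k$,
\begin{equation}\label{eq:firstentry}
\E\sum_{k:\lambda_k\in I}\big(x^{(k)}_1\big)^2\le\sqrt n\,|I|.
\end{equation}
\end{lemma}

The proof is given in Appendix \ref{app:minami}.

\subsection{The commutator with the shift}

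The matrices $TU$ and $UT$ differ only in the first row and in the last column. More precisely, if $v=n^{-1/2}(t_1,\ldots,t_{n-1},0)^\top$, then
\begin{equation}\label{eq:comm}
TU-UT=e_1v^\top-(Rv)e_n^\top.
\end{equation}
In particular, this commutator has rank at most two.

\section{Study of an isolated pair of eigenvalues}\label{sec:pair}

This section is deterministic. We consider an even eigenvector $x$ and an odd eigenvector $y$ of $T$, with eigenvalues $\lambda_x$ and $\lambda_y$, and two numbers $0<\varepsilon\le\delta$. We assume that $|\lambda_x-\lambda_y|\le\varepsilon$, and that the other $n-2$ eigenvalues are at distance at least $\delta$ from $\lambda_x$. Let $P$ be the orthogonal projection on the span of $x$ and $y$, and let $Q=I_n-P$.

\begin{lemma}\label{le:cluster}
The range of $P$ contains a unit vector $z$ such that $\|QUz\|\le3\sqrt{\varepsilon/\delta}$.
\end{lemma}

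\begin{proof}
Subtracting a multiple of the identity from $T$, we may assume that $\lambda_x=0$. Then $\|TP\|\le\varepsilon$. The inverse of $T$ on the range of $Q$, extended by zero, is a matrix $H$ with $\|H\|\le1/\delta$. Put $D=\varepsilon^{-1/2}P+\delta^{1/2}H$. A block computation gives
\[
D(TU-UT)D=\sqrt{\delta/\varepsilon}\;V+V_1+V_2,\qquad V=QUP-PUQ,
\]
where
\[
V_1=\varepsilon^{-1}P(TU-UT)P+\delta\,(QUH-HUQ),\qquad
V_2=\sqrt{\delta/\varepsilon}\;(TPUH-HUPT).
\]
The matrix $V_1$ is block diagonal with norm at most $2$. The matrix $V_2$ is block off-diagonal with norm at most $\sqrt{\varepsilon/\delta}\le1$. By \eqref{eq:comm}, $V$ is thus within $3\sqrt{\varepsilon/\delta}$ of a matrix of rank at most two. Its third singular value is therefore at most $3\sqrt{\varepsilon/\delta}$.

The non-zero singular values of $V$ are those of $QUP$ together with those of $PUQ$. These two lists coincide, because $R$ commutes with $P$ and hence $R(QUP)R=(PUQ)^\top$. The third singular value of $V$ is consequently the second singular value of $QUP$. As $P$ has rank two, the lemma follows.
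\end{proof}

\begin{proposition}\label{pr:jacobian}
Under the same hypotheses, for each $\ell>0$,
\[
\sum_{\substack{i,j\in\mathcal M\\|\theta_i-\theta_j|\ge\ell}}\frac{|\mathcal J_{ij}|}{|\theta_i-\theta_j|}\le C+\frac C\ell\Big(\sqrt{\varepsilon/\delta}+|x_1|+|y_1|\Big).
\]
\end{proposition}

\begin{proof}
Write $z=\alpha x+\beta y$ and $PUz=\alpha'x+\beta'y$, where $\alpha^2+\beta^2=1$ and $|\alpha'|,|\beta'|\le1$. The functions $\widehat{Uz}(\theta)$ and $e^{\ii\theta}\hat z(\theta)$ differ by a term of modulus $|z_n|\le|x_1|+|y_1|$. By \eqref{eq:symbol} and Lemma \ref{le:cluster}, the sequence
\[
e^{\ii\theta_j}(\alpha X_j+\ii\beta Y_j)-(\alpha'X_j+\ii\beta'Y_j),\qquad j=1,\ldots,n,
\]
has Euclidean norm at most $\kappa=3\sqrt{\varepsilon/\delta}+|x_1|+|y_1|$. Its real and imaginary parts are
\[
(\alpha\cos\theta_j-\alpha')X_j-\beta\sin\theta_j\,Y_j
\qquad\text{and}\qquad
\alpha\sin\theta_j\,X_j+(\beta\cos\theta_j-\beta')Y_j.
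\]

Assume that $|\beta|\ge1/\sqrt2$, and let $\psi(\theta)=(\alpha\cos\theta-\alpha')/(\beta\sin\theta)$. On $[\pi/4,3\pi/4]$ we have $|\psi|\le4$, and $\psi^2$ is Lipschitz with an absolute constant. The bound on the real part gives $\sum_{j\in\mathcal M}(Y_j-\psi(\theta_j)X_j)^2\le4\kappa^2$. By the Cauchy--Schwarz inequality, the numbers $\zeta_j=|Y_j^2-\psi(\theta_j)^2X_j^2|$ satisfy $\sum_{j\in\mathcal M}\zeta_j\le10\kappa$. For $i,j\in\mathcal M$,
\[
|\mathcal J_{ij}|\le C\,X_i^2X_j^2\,|\theta_i-\theta_j|+X_i^2\zeta_j+X_j^2\zeta_i.
\]
Since $\sum_jX_j^2=1$, the result follows by summation. If $|\beta|<1/\sqrt2$, then $|\alpha|>1/\sqrt2$. We then use the imaginary part and exchange the roles of $X$ and $Y$.
\end{proof}

\section{Creation of a double eigenvalue by means of orthogonal polynomials}\label{sec:double}

Throughout this section, $\lambda\in[-E_0,E_0]$ is fixed.

\subsection{Expressing the inverse through orthogonal polynomials}

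Let $\widetilde T$ be the restriction to even vectors of the upper left $(n-1)\times(n-1)$ block of $T$. Identities \eqref{eq:symbol} also hold for this block. Hence, on the even subspace of $\R^{n-1}$,
\begin{equation}\label{eq:frame}
\widetilde T=\sum_jd_ju_ju_j^\top,\qquad\sum_ju_ju_j^\top=I,\qquad
u_j=n^{-1/2}\big(\cos((l-n/2)\theta_j)\big)_{l=1,\ldots,n-1}.
\end{equation}
When $\widetilde T-\lambda$ is invertible, we set
\[
G_j=u_j^\top(\widetilde T-\lambda)^{-1}u_j.
\]
This is the counterpart of the quadratic form studied in \cite{LM}. Here it can have either sign.

Let $m=\lfloor n/2\rfloor$. Put $\omega(\theta)=1$ if $n$ is even and $\omega(\theta)=\cos(\theta/2)$ if $n$ is odd. The transforms of the even vectors of $\R^{n-1}$ are exactly the functions $\omega(\theta)p(\cos\theta)$ with $p$ a real polynomial of degree less than $m$. With $q_j=\cos\theta_j$ and $\omega_j=\omega(\theta_j)^2/n$, we define a linear form on polynomials by
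\[
\mathcal L(p)=\sum_j(d_j-\lambda)\,\omega_j\,p(q_j).
\]
The bilinear form of $\widetilde T-\lambda$ is then $(p,r)\mapsto\mathcal L(pr)$.

\begin{lemma}\label{le:double}
Assume that $p\ne0$ has degree less than $m$, and that $\mathcal L(pr)=0$ whenever $\deg r\le m$. Then $\lambda$ is an eigenvalue of both $T^+$ and $T^-$.
\end{lemma}

\begin{proof}
There are an even $x$ and an odd $y$ in $\R^n$, both non-zero, such that
\[
\hat x(\theta)=\cos(\theta/2)\,\omega(\theta)p(\cos\theta),\qquad
\hat y(\theta)=\ii\sin(\theta/2)\,\omega(\theta)p(\cos\theta).
\]
If $x'\in\R^n$ is even, then $\cos(\theta/2)\widehat{x'}(\theta)=\omega(\theta)r(\cos\theta)$ with $\deg r\le m$. By \eqref{eq:symbol}, $x'^\top(T-\lambda)x=\mathcal L(pr)=0$. If $y'$ is odd, then $-\ii\sin(\theta/2)\widehat{y'}(\theta)$ has the same form, and $y'^\top(T-\lambda)y=0$.
\end{proof}

Assume now that $\widetilde T-\lambda$ is invertible. There is a unique symmetric kernel $\mathcal K$, of degree less than $m$ in each variable, such that
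\begin{equation}\label{eq:reproducing}
\mathcal L\big(\mathcal K(\cdot,q')\,r\big)=r(q')\qquad\text{for }\deg r<m.
\end{equation}
It satisfies $G_j=\omega_j\mathcal K(q_j,q_j)$. Let $\Pi$ be the monic polynomial of degree $m$ that is $\mathcal L$-orthogonal to all polynomials of lower degree. Let $A(q')$ be the coefficient of $q^{m-1}$ in $\mathcal K(q,q')$. The Christoffel--Darboux formula reads
\begin{equation}\label{eq:CD}
(q-q')\,\mathcal K(q,q')=\Pi(q)A(q')-A(q)\Pi(q').
\end{equation}
It needs no positivity. Indeed, the difference of the two sides has degree less than $m$ in $q$. Let $r$ be a polynomial of degree less than $m$, and let $a$ be its coefficient of $q^{m-1}$. Then $\mathcal L(Ar)=a$, and $(q-q')r-a\Pi$ has degree less than $m$. Pairing either side of \eqref{eq:CD} with $r$ therefore gives $-a\Pi(q')$, and \eqref{eq:CD} follows from the non-degeneracy of the form.

\subsection{Modifying the symbol at two frequencies}

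We call $(k_1,\ldots,k_5)\in\mathcal M^5$ an \emph{$\ell$-configuration} if $\ell\le|\theta_{k_a}-\theta_{k_b}|\le9\ell$ for all $a\ne b$. The ratio of any two distances between the points $q_{k_a}$ is then at most $9\sqrt2<13$. We fix the signs
\[
(\sigma_1,\ldots,\sigma_5)=(1,1,-1,-1,-1).
\]

\begin{lemma}\label{le:five}
Let $(k_1,\ldots,k_5)$ be an $\ell$-configuration and let $K>0$. Assume that $\widetilde T-\lambda$ is invertible and that $\sigma_aG_{k_a}\ge1/K$ for each $a$. Then there are two indices $i\ne j$ in the configuration with the following property. By changing $d_i$ and $d_j$ by at most $26K$ each, one can make $\lambda$ an eigenvalue of both $T^+$ and $T^-$.
\end{lemma}

\begin{proof}
All indices below belong to the configuration. Put $\beta_i=\Pi(q_i)$.

Suppose first that $\beta_i=0$ for some $i$. Then \eqref{eq:reproducing} with $q'=q_i$ also holds for $r=\Pi$, hence for all $r$ of degree at most $m$. Replace $d_i$ by $d_i-1/G_i$. Lemma \ref{le:double} then applies with $p=\mathcal K(\cdot,q_i)$, and $j$ is arbitrary.

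We now assume that no $\beta_i$ vanishes, and define
\[
\gamma_i=\frac{\mathcal K(q_i,q_i)}{\beta_i^2},\qquad
\vartheta_i=-\frac{A(q_i)}{\beta_i},\qquad
\Delta_{ij}=\frac{\vartheta_i-\vartheta_j}{q_i-q_j}.
\]
The number $\gamma_i$ has the sign of $G_i$, and \eqref{eq:CD} gives $\mathcal K(q_i,q_j)=\beta_i\beta_j\Delta_{ij}$. We claim that some pair $i\ne j$ satisfies
\begin{equation}\label{eq:goodpair}
|1-\Delta_{ij}/\gamma_i|\ge\tfrac1{26}\qquad\text{and}\qquad|1-\Delta_{ij}/\gamma_j|\ge\tfrac1{26}.
\end{equation}
If not, we can attach each pair to one of its elements for which the inequality fails. There are six pairs with opposite signs and only five indices. Two such pairs, $\{i,j\}$ and $\{i,j'\}$, are thus attached to the same index $i$. Since
\[
(q_j-q_{j'})\Big(\frac{\Delta_{jj'}}{\gamma_i}-1\Big)=(q_j-q_i)\Big(\frac{\Delta_{ij}}{\gamma_i}-1\Big)-(q_{j'}-q_i)\Big(\frac{\Delta_{ij'}}{\gamma_i}-1\Big),
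\]
we obtain $|\Delta_{jj'}/\gamma_i-1|<1$. Hence $\Delta_{jj'}$ has the sign of $\gamma_i$, which is opposite to the sign of $\gamma_j$ and of $\gamma_{j'}$. The pair $\{j,j'\}$ then satisfies \eqref{eq:goodpair}, which is a contradiction.

For a pair satisfying \eqref{eq:goodpair}, let $p=\mathcal K(\cdot,q_i)/\beta_i-\mathcal K(\cdot,q_j)/\beta_j$. We have
\begin{equation}\label{eq:twopoint}
\mathcal L(pr)=\frac{r(q_i)}{\beta_i}-\frac{r(q_j)}{\beta_j}\qquad\text{for }\deg r\le m.
\end{equation}
This follows from \eqref{eq:reproducing} when $\deg r<m$, and both sides vanish for $r=\Pi$. Moreover,
\[
\omega_ip(q_i)=\frac{G_i}{\beta_i}\Big(1-\frac{\Delta_{ij}}{\gamma_i}\Big),\qquad
\omega_jp(q_j)=-\frac{G_j}{\beta_j}\Big(1-\frac{\Delta_{ij}}{\gamma_j}\Big),
\]
so that $p\ne0$. We replace $d_i$ and $d_j$ by
\[
d_i-\frac1{G_i(1-\Delta_{ij}/\gamma_i)}\qquad\text{and}\qquad d_j-\frac1{G_j(1-\Delta_{ij}/\gamma_j)}.
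\]
These changes are at most $26K$ in modulus, and they cancel the right hand side of \eqref{eq:twopoint}. Lemma \ref{le:double} applies to the modified symbol.
\end{proof}

\subsection{Controlling the signs of the quantities $G_j$}

\begin{lemma}\label{le:signs}
There are constants $K\ge1$ and $c,C>0$, depending only on $E_0$, such that the following holds for every $\ell$-configuration with $n\ell\ge C$. With $\PP'$-probability at least $c$, the matrix $\widetilde T-\lambda$ is invertible and
\begin{equation}\label{eq:event}
|t_0|\le K,\qquad|d_{k_a}|\le K,\qquad\sigma_aG_{k_a}\ge1/K\qquad(a=1,\ldots,5).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf D(\phi)=\sin((n-1)\phi/2)/\sin(\phi/2)$. We have
\[
u_j^\top u_k=\frac1{2n}\big(\mathsf D(\theta_j-\theta_k)+\mathsf D(\theta_j+\theta_k)\big).
\]
For $k\in\mathcal M$ and any $j$, this gives $|u_j^\top u_k|\le C/(1+|j-k|)$ and $\|u_k\|^2=\frac12+O(1/n)$. The matrix $W=(u_{k_1},\ldots,u_{k_5})$ thus satisfies $W^\top W\ge\frac13I_5$ when $n\ell$ is large enough. We set
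\[
M(d)=W^\top(\widetilde T(d)-\lambda)^{-1}W.
\]
The matrices $\widetilde T(d)-\lambda$ and $M(d)$ are invertible for almost every $d$, because their determinants are rational functions that do not vanish at $d=(\lambda+1,\ldots,\lambda+1)$.

\medskip\noindent\emph{Step 1: a complex translation of the symbol.} Let $b_j=\sum_a(1+|j-k_a|)^{-2/3}$, so that $\|b\|\le C$. The matrix $B=\sum_jb_ju_ju_j^\top$ is positive definite on the even subspace. Hence
\[
F(\tau)=-M(d-\tau b)^{-1}=-\big(W^\top(\widetilde T-\lambda-\tau B)^{-1}W\big)^{-1}
\]
is a rational function of $\tau$, with symmetric values. Its imaginary part is positive definite when $\Imm\tau>0$.

Let $\xi\in\R^5$ be a unit vector, and put $u=W\xi$ and $z=(\widetilde T-\lambda-\ii B)^{-1}u$. By \eqref{eq:frame},
\[
\xi^\top\big(\Imm M(d-\ii b)\big)\xi=\sum_jb_j|u_j^\top z|^2,\qquad
\frac13\le\|u\|^2=\sum_j(d_j-\lambda-\ii b_j)(u_j^\top u)(u_j^\top z).
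\]
The Cauchy--Schwarz inequality shows that $\Imm M(d-\ii b)\ge(9\Theta)^{-1}I_5$, where
\[
\Theta=\sum_{a=1}^5\sum_{j=1}^n\frac{|d_j-\lambda-\ii b_j|^2\,(u_j^\top u_{k_a})^2}{b_j}.
\]
Therefore $\|F(\ii)\|\le9\Theta$. In addition, $\E'\Theta\le C\sum_{p\ge0}(1+p)^{-4/3}\le C$.

\medskip\noindent\emph{Step 2: return to real translations.} We apply \eqref{eq:kolmogorov} to the functions $\xi^\top F(\tau)\xi$ with $\xi=e_a+e_{a'}$, $1\le a\le a'\le5$. These functions determine the entries of $F$, and we obtain
\[
\int_0^1\E'\|F(\tau)\|^{1/2}\,d\tau\le C.
\]
We fix a deterministic $\tau\in[0,1]$ for which the integrand is at most $C$. By Markov's inequality there is $K_1\ge1$, depending only on $E_0$, such that with probability at least $1/2$,
\begin{equation}\label{eq:half}
\|M(d-\tau b)^{-1}\|\le K_1,\qquad|t_0|\le K_1,\qquad\max_a|d_{k_a}|\le K_1.
\end{equation}

\medskip\noindent\emph{Step 3: imposing the signs.} Let $h=-\tau b+3K_1\sum_a\sigma_ae_{k_a}$ and $\Sigma=3K_1\operatorname{diag}(\sigma_a)$. The vector $h$ is deterministic and $\|h\|\le C$. By the resolvent identity, almost surely,
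\[
M(d+h)=\big(\Sigma+M(d-\tau b)^{-1}\big)^{-1}.
\]
On the event \eqref{eq:half}, we thus have $\|M(d+h)-\Sigma^{-1}\|\le1/(6K_1)$, and so $\sigma_aM(d+h)_{aa}\ge1/(6K_1)$. Translating $d$ by $h$ changes $t_0$ and each $d_{k_a}$ by at most $\|h\|$. Consequently $d+h$ satisfies \eqref{eq:event} with probability at least $1/2$, for $K=6K_1+C$. Inequality \eqref{eq:shift} completes the proof.
\end{proof}

From now on $K$ is the constant of Lemma \ref{le:signs}. For $i\ne j$, let $\mathcal D_{ij}(\lambda)$ be the event that the following two conditions hold:
\begin{itemize}
\item $|n^{-1/2}\sum_{k\ne i,j}d_k|\le2K$;
\item for some value of $(d_i,d_j)$ in $[-27K,27K]^2$, $\lambda$ is an eigenvalue of both $T^+$ and $T^-$.
\end{itemize}
This event depends only on $(d_k)_{k\ne i,j}$. We also define
\[
\mathcal P_\ell=\{(i,j)\in\mathcal M^2:\ell\le|\theta_i-\theta_j|<10\ell\}.
\]

\begin{proposition}\label{pr:lower}
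If $\ell\le1/10$ and $n\ell\ge C$, then
\[
\sum_{(i,j)\in\mathcal P_\ell}\PP'\big(\mathcal D_{ij}(\lambda)\big)\ge c\,n^2\ell.
\]
\end{proposition}

\begin{proof}
The interval $[\pi/4,3\pi/4]$ contains at least $1/(12\ell)$ disjoint blocks $[\phi,\phi+9\ell)$. In one block, consider the five intervals $[\phi+2(a-1)\ell,\phi+(2a-1)\ell)$, $a=1,\ldots,5$. Each contains at least $n\ell/4$ frequencies, and choosing one frequency in each gives an $\ell$-configuration. For such a choice, Lemmas \ref{le:five} and \ref{le:signs} give
\[
\sum_{a<a'}\PP'\big(\mathcal D_{k_ak_{a'}}(\lambda)\big)\ge c.
\]
Averaging over all choices, we see that the pairs of one block contribute at least $c(n\ell)^2$. It remains to sum over the blocks.
\end{proof}

\section{Evaluation of the number of small spacings}\label{sec:count}

We now prove Theorem \ref{th:gauss}. We fix $s$ and $I$ as in item (i), and we may assume that $I$ is closed. Let $\mathcal C$ be the set of even eigenvectors $x$, one for each eigenvalue, such that $\lambda_x\in I$ and $\dist(\lambda_x,\spec T^-)\le s/n$. To each $x\in\mathcal C$ we associate an odd eigenvector $y$ whose eigenvalue is closest to $\lambda_x$. This defines $\mathcal J_{ij}$ for $x\in\mathcal C$. Clearly $\#\mathcal C\le N_2(I,s)$.

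\subsection{From double eigenvalues to small spacings}

\begin{lemma}\label{le:areastep}
For $i\ne j$,
\[
\int_I\PP'\big(\mathcal D_{ij}(\lambda)\big)\,d\lambda\le C\,\E\sum_{x\in\mathcal C}\Big(\frac ns|\mathcal J_{ij}|+X_i^2+X_j^2\Big).
\]
\end{lemma}

\begin{proof}
We fix $(d_k)_{k\ne i,j}$ and let $(d_i,d_j)$ vary in the square $\mathcal B=[-27K-1,27K+1]^2$. Let $\lambda_a^+$ be the ordered eigenvalues of $T^+$, and let $\eta_a=\dist(\lambda_a^+,\spec T^-)$. These are Lipschitz functions of $(d_i,d_j)$. The sets
\[
\mathcal B_a=\{(d_i,d_j)\in\mathcal B:\lambda_a^+\in I,\ \eta_a\le s/n\}
\]
are compact. Let $\mathcal S_0$, $\mathcal S_1$ and $\mathcal S_2$ be the unions over $a$ of the images of $\mathcal B_a$ under the maps $(\lambda_a^+,\eta_a)$, $(\lambda_a^+,d_i)$ and $(\lambda_a^+,d_j)$ respectively. Almost everywhere, the Jacobians of these maps have moduli $|\mathcal J_{ij}|$, $X_j^2$ and $X_i^2$.

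Let $\lambda\in I$ be such that $\mathcal D_{ij}(\lambda)$ occurs. Since $d_i$ and $d_j$ enter $T^+$ through rank-one matrices, $\det(T^+-\lambda)$ is affine in each of them. Its zero set is thus a hyperbola, one or two lines, or the whole plane. This set contains a continuous path that starts at the point given by $\mathcal D_{ij}(\lambda)$ and stays in $\mathcal B$ until it reaches the boundary. Along the path, $\dist(\lambda,\spec T^-)$ is continuous and starts from $0$. There are two cases.
\begin{itemize}
\item The distance reaches $s/n$. Then $\{\lambda\}\times[0,s/n]\subset\mathcal S_0$.
\item The distance stays below $s/n$. Then the path lies in $\bigcup_a\mathcal B_a$, and one of its coordinates covers an interval of length at least $1$. The section at $\lambda$ of $\mathcal S_1$ or of $\mathcal S_2$ has measure at least $1$.
\end{itemize}
Fubini's theorem and \eqref{eq:area} now give
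\[
|\{\lambda\in I:\mathcal D_{ij}(\lambda)\text{ occurs}\}|
\le\frac ns|\mathcal S_0|+|\mathcal S_1|+|\mathcal S_2|
\le\int_{\mathcal B}\sum_{x\in\mathcal C}\Big(\frac ns|\mathcal J_{ij}|+X_i^2+X_j^2\Big).
\]
We integrate this inequality over the $(d_k)_{k\ne i,j}$ that satisfy the first condition in the definition of $\mathcal D_{ij}$. For these values and for $(d_i,d_j)\in\mathcal B$, the Gaussian density of $(d_i,d_j)$ is bounded below and $|t_0|\le C$. By \eqref{eq:density}, the integral of the right hand side is at most $C$ times the expectation under $\PP$.
\end{proof}

\subsection{Summing over the scales: proof of item (i)}

Let $L=\lfloor\frac14\log_{10}(1/s)\rfloor$. Since $s\le10^{-4}$, we have $L\ge c\log(1/s)$. We use the scales $\ell=10^{-1},\ldots,10^{-L}$, which are all at least $s^{1/4}$. For $n\ge n_0(s,E_0)$, Proposition \ref{pr:lower} applies to each of them and to each $\lambda\in I$.

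We sum Lemma \ref{le:areastep} over $\mathcal P_\ell$. Each index belongs to at most $Cn\ell$ pairs, so
\[
c\,n^2\ell\,|I|\le\frac ns\,\E\sum_{x\in\mathcal C}\ \sum_{(i,j)\in\mathcal P_\ell}|\mathcal J_{ij}|+n\ell\,\E\,\#\mathcal C.
\]
We multiply by $s/(n\ell)$ and sum over the $L$ scales. The sets $\mathcal P_\ell$ are disjoint, and $1/\ell\le10/|\theta_i-\theta_j|$ on $\mathcal P_\ell$. Since $Ls\le1$, we obtain
\begin{equation}\label{eq:scales}
c\,n|I|\,sL\le\E\sum_{x\in\mathcal C}\Psi(x)+\E N_2(I,s),\qquad
\Psi(x)=\sum_{\substack{i,j\in\mathcal M\\|\theta_i-\theta_j|\ge s^{1/4}}}\frac{|\mathcal J_{ij}|}{|\theta_i-\theta_j|}.
\end{equation}

Consider first the $x\in\mathcal C$ for which two other eigenvalues lie within $\sqrt s/n$ of $\lambda_x$. There are at most $N_3(I,s)$ of them, and for these we use the trivial bound $\Psi(x)\le2s^{-1/4}$.

For every other $x\in\mathcal C$, Proposition \ref{pr:jacobian} applies with $\varepsilon=s/n$, $\delta=\sqrt s/n$ and $\ell=s^{1/4}$. It gives
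\[
\Psi(x)\le C+Cs^{-1/4}(|x_1|+|y_1|)\le C+Cs^{-1/2}(x_1^2+y_1^2).
\]
Distinct such $x$ have distinct partners $y$, because $2s\le\sqrt s$. Their eigenvalues and those of their partners lie in the $1/n$-neighbourhood of $I$, whose length is at most $3|I|$. By \eqref{eq:firstentry} and \eqref{eq:scales},
\[
c\,n|I|\,s\log\frac1s\le\E N_2(I,s)+s^{-1/4}\,\E N_3(I,s)+s^{-1/2}\sqrt n\,|I|.
\]
For $n\ge n_0(s,E_0)$, the last term is less than half of the left hand side. This proves \eqref{eq:main}.

\subsection{Comparison with the Poisson law: proof of items (ii) and (iii)}

Suppose that a subsequence of $\Xi_n$ converges in law to a process whose two-point and three-point correlation functions are bounded by $M_0$ on $[-1,2]^2$ and $[-1,2]^3$. Take $I=[E,E+1/n]$. The counts $N_2$ and $N_3$ are defined by closed conditions, so they are upper semicontinuous functions of $\Xi_n$ in the vague topology. They are bounded by $\Xi_n([0,1])$, which has a bounded second moment by Lemma \ref{le:minami}. Along the subsequence we therefore have
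\[
\limsup\E N_2(I,s)\le2M_0s,\qquad\limsup\E N_3(I,s)\le4M_0s^{3/2}.
\]
Inequality \eqref{eq:main} then gives $c\log(1/s)\le2M_0+4M_0s^{1/4}$ for all small $s$, which is impossible. This proves (ii).

Let $\Lambda$ be a Lipschitz constant of $F_\mu$, so that $\tilde g_k\le\Lambda g_k$. An index $k$ with $1<k<n$ that is counted by $N_2$ satisfies $\min(\tilde g_{k-1},\tilde g_k)\le\Lambda s$. If $k$ is counted by $N_3$, then $\lambda_k$ and its two nearest neighbours are three consecutive eigenvalues. Their middle index $l\in\{k-1,k,k+1\}$ satisfies
\[
\min(\tilde g_{l-1},\tilde g_l)\le\Lambda s,\qquad\max(\tilde g_{l-1},\tilde g_l)\le\Lambda\sqrt s,
\]
and $\lambda_l\in I$ except for at most two values of $k$. If a subsequence converged as in (iii), the portmanteau theorem would give
\[
\limsup\frac{\E N_2(I,s)}n\le2\Lambda s\,\mu(I),\qquad
\limsup\frac{\E N_3(I,s)}n\le6\Lambda^2s^{3/2}\mu(I).
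\]
This again contradicts \eqref{eq:main} for small $s$, and the proof of Theorem \ref{th:gauss} is complete.

\section{Study of a single spacing for general entries}\label{sec:general}

In this section Assumption \ref{as:general} is in force. Let $(x^{(k)})$ be an orthonormal basis of even or odd eigenvectors of $T$, and let $S=U-U^\top$. Then $\|S\|\le2$ and $x^\top Sx=0$ for every real $x$. The following lemma is proved in Appendix \ref{app:moments}.

\begin{lemma}\label{le:moments}
For each bounded interval $I$, $\ n^{-1}\E\sum_{k:\lambda_k\in I}\|Sx^{(k)}\|^2\to2\mu(I)$.
\end{lemma}

With $v$ as in \eqref{eq:comm}, we define
\[
\nu_k=\big(x_1^{(k)}\big)^2+\big(v^\top x^{(k)}\big)^2,\qquad\nu=\sum_k\nu_k\,\delta_{\lambda_k}.
\]
We have $\E\,\nu(\R)=1+\E\|v\|^2\le2$. We write $3I$ for the interval with the same centre as $I$ and three times its length.

\begin{lemma}\label{le:isolated}
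Let $\delta>0$ and $\mathcal I=\{k:\lambda_k\in I,\ r_k>n\delta\}$. Then
\[
\sum_{k\in\mathcal I}\|Sx^{(k)}\|\le\frac4\delta\Big(\nu(3I)+\frac{n\delta^2}{|I|^2}\,\nu(\R)\Big).
\]
\end{lemma}

\begin{proof}
Each eigenvector is even or odd. Identity \eqref{eq:comm} and the Cauchy--Schwarz inequality thus give $|\lambda_l-\lambda_k|\,|x^{(l)\top}Ux^{(k)}|\le\sqrt{\nu_k\nu_l}$. Expanding $Sx^{(k)}$ in the basis of eigenvectors, we obtain for $k\in\mathcal I$
\[
\|Sx^{(k)}\|\le2\sqrt{\nu_k}\,\Big(\sum_{l\ne k}\frac{\nu_l}{(\lambda_l-\lambda_k)^2}\Big)^{1/2}.
\]
A second use of the Cauchy--Schwarz inequality leads to
\[
\sum_{k\in\mathcal I}\|Sx^{(k)}\|\le2\sqrt{\nu(I)}\,\Big(\sum_l\nu_l\sum_{k\in\mathcal I,\,k\ne l}\frac1{(\lambda_l-\lambda_k)^2}\Big)^{1/2}.
\]
For $k\in\mathcal I$, the eigenvalue $\lambda_k$ is at distance more than $\delta$ from every other one. The inner sum is therefore at most $2\sum_{p\ge1}(p\delta)^{-2}\le4/\delta^2$. It is also at most $n/|I|^2$ when $\lambda_l\notin3I$. The lemma follows.
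\end{proof}

We now prove Theorem \ref{th:general}. Take $\delta=\varepsilon|I|/(n\mu(I))$, so that $n\delta^2\to0$. Since $\frac12\|Sx^{(k)}\|^2\le\|Sx^{(k)}\|\le2$, Lemma \ref{le:moments} gives
\[
\frac1n\,\E\sum_{k\in\mathcal I}\|Sx^{(k)}\|\ge\mu(I)\big(1-2f_n(I,\varepsilon)\big)-o(1).
\]
Comparing with Lemma \ref{le:isolated}, we find
\[
1-2f_n(I,\varepsilon)\le\frac{4\,\E\,\nu(3I)}{\varepsilon|I|}+o(1).
\]
If $\limsup_nf_n(I,\varepsilon)\le1/4$, it follows that $\liminf_n\E\,\nu(3I)\ge\varepsilon|3I|/24$.

Consider finitely many such intervals $I$ for which the intervals $3I$ are disjoint. Since $\E\,\nu(\R)\le2$, the total length of the $3I$ is at most $48/\varepsilon$. By Vitali's covering lemma, every finite union of such intervals $I$ has measure at most $144/\varepsilon$. The intervals are open, so the same bound holds for every compact subset of their full union. This proves (i).

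Finally, $N_2(I,s)\le1+2\,\#\{k<n:\lambda_k\in I,\ g_k\le s\}$ and $2(1-e^{-1/10})<1/4$. If the spacing is exponential at $E$, every short enough open interval $I$ centred at $E$ thus satisfies $\limsup_nf_n(I,1/10)\le1/4$. Item (ii) follows from (i) with $\varepsilon=1/10$.

\appendix

\section{Proof of Lemma \ref{le:minami}}\label{app:minami}

By \eqref{eq:density} we have $\PP\le\sqrt2\,\PP'$. For the first assertion it is thus enough to work under $\PP'$, with one of the two matrices $T^\pm$ at a time. We drop the sign from the notation. Let $N$ be the number of eigenvalues of this matrix in $I$, and let $\chi$ be its spectral projection on $I$. Then $N=\sum_jw_j^\top\chi w_j$.

As $d_j$ varies over $\R$, the ordered eigenvalues are non-decreasing. By rank-one interlacing, their ranges have disjoint interiors. The sum of the derivatives of those lying in $I$ is $w_j^\top\chi w_j$. Hence the integral of $w_j^\top\chi w_j$ with respect to $d_j$ is at most $|I|$. The density of $d_j$ is at most $1$, so $\E'N\le n|I|$.

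Let $N^{(j)}$ be the same count after $d_j$ has been replaced by an independent copy. Interlacing gives $N-1\le N^{(j)}$, and $N^{(j)}$ does not depend on $d_j$. Therefore
\[
\E'N(N-1)\le\sum_j\E'\big[w_j^\top\chi w_j\,N^{(j)}\big]\le n|I|\,\E'N\le n^2|I|^2.
\]

To prove \eqref{eq:firstentry}, we condition on $t_1,\ldots,t_{n-1}$. The eigenvectors are then fixed, and each eigenvalue is a constant plus $t_0/\sqrt n$. It belongs to $I$ with conditional probability at most $\sqrt n\,|I|$. We conclude with $\sum_k(x_1^{(k)})^2=1$.

\section{Proof of Lemma \ref{le:moments}}\label{app:moments}

The $p$th moment of the positive measure $n^{-1}\E\sum_k\|Sx^{(k)}\|^2\delta_{\lambda_k}$ is $n^{-1}\E\Tr(T^pS^\top S)$, where
\[
S^\top S=2I_n-e_1e_1^\top-e_ne_n^\top-U^2-(U^\top)^2.
\]
An entry of $\E T^p$ is a sum of terms $n^{-p/2}\,\E[t_{|h_1|}\cdots t_{|h_p|}]$, in which the steps $h_1,\ldots,h_p$ have a prescribed sum. A term vanishes unless each value taken by the $|h_a|$ is taken at least twice. There are $O(n^{p/2})$ such sequences, so $(\E T^p)_{11}$ and $(\E T^p)_{nn}$ are bounded.

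In $\E\Tr(T^pU^2)$ and $\E\Tr(T^p(U^\top)^2)$, the steps add up to $\pm2$. The sequences with fewer than $p/2$ distinct absolute values number $O(n^{(p-1)/2})$. If there are exactly $p/2$ such values, the condition on the sum either cannot be met or determines one value from the others. This leaves $O(n^{p/2-1})$ sequences. The normalised traces are thus $O(n^{-1/2})$.

Consequently, $n^{-1}\E\Tr(T^pS^\top S)$ converges to the $p$th moment of $2\mu$. Since $\mu$ is determined by its moments and has no atoms, the lemma follows.

\end{document}
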